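\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\BF}{\mathrm{BF}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Ein}{\mathcal{E}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\BSO}{BSO_{\otimes}}
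\newcommand{\dd}{\mathsf{d}}

\title{Periodic Families of $K3$-Bundles and the Space of Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By inserting periodic families of four-discs into the $K3$ manifold, we construct smooth $K3$-bundles over $S^{n+1}$, for all $n\equiv 0,1 \bmod 8$, that are topologically trivial and carry no fibrewise Einstein metric. We detect them with a Seiberg--Witten invariant in real $K$-theory. Its computation uses a connected sum formula along finite coverings, which relates the invariant to the action of the little discs operad.

It follows that every path component of the space of Einstein metrics on the $K3$ manifold has $2$-torsion in $\pi_n$ for all such $n\geq 1$. In particular, no component is contractible, and the components of the Teichm\"uller space are not classifying spaces for the identity component of the diffeomorphism group.
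\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric is \emph{Einstein} if its Ricci tensor is a constant multiple of the metric. The smooth four-manifold $K$ underlying a $K3$ surface carries such metrics by Yau's theorem \cite{Yau}, and Hitchin showed that all of them are hyperk\"ahler \cite{HitchinEinstein}. We write $\Ein$ for the space of Einstein metrics on $K$ with the smooth topology.

The \emph{Teichm\"uller space} $\Teich=\Ein/\Diff(K)_0$ is well understood. Up to scaling, the Torelli theorem identifies each of its components with the complement of an arrangement of codimension three in the Grassmannian of positive three-planes in $H^2(K;\R)$, see \cite[Section 12.K]{Besse}. The universal family over $\Teich$ is classified by a map
\begin{equation}\label{eq:comparison}
\Teich\longrightarrow B\Diff(K)_0
\end{equation}
with homotopy fibre $\Ein$. Much of what is known about smooth $K$-bundles comes from this family. It gives the non-vanishing of characteristic classes in \cite{GKT}, and Baraglia \cite{BaragliaK3} used it to split a free abelian group of infinite rank off $\pi_1(\Diff(K))$.

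For closed surfaces, and for closed spherical and hyperbolic three-manifolds, the space of Einstein metrics is contractible \cite{EarleEells,BamlerKleiner}. In dimension three, this is the generalised Smale conjecture. Kang, Park and Taniguchi \cite{KPT} recently found an exotic diffeomorphism of $K$, which by the Torelli theorem means that $\Ein$ is disconnected. This leaves the analogue of the Smale conjecture for the identity component: \emph{are the path components of $\Ein$ contractible?} Equivalently, does \eqref{eq:comparison} make each component of $\Teich$ a finite-dimensional model for $B\Diff(K)_0$? To our knowledge, no non-trivial homotopy group of $\Ein$ was known in any positive degree. We answer the question in the negative.

\begin{thmx}\label{thm:A}
Let $g$ be an Einstein metric on $K$, and let $n\geq 1$ satisfy $n\equiv 0,1 \bmod 8$. Then $\pi_n(\Ein,g)$ contains an element of order two. In particular, no path component of $\Ein$ is simply connected.
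\end{thmx}

As in Hitchin's work on positive scalar curvature \cite{HitchinSpinors}, the classes arise by pulling $g$ back along diffeomorphisms supported in a fixed disc $D^4\subset K$. By a \emph{disc bundle} we mean a smooth $D^4$-bundle $\Delta\to B$ that is trivialised near its boundary. Disc bundles are classified by $X=B\Diff_\partial(D^4)$. Replacing $B\times D^4$ by $\Delta$ inside $B\times K$ gives a $K$-bundle $K_\Delta\to B$, and Theorem \ref{thm:A} follows from a statement about these bundles.

\begin{thmx}\label{thm:B}
For every $n\geq 0$ with $n\equiv 0,1 \bmod 8$, there is a disc bundle $\Delta_n\to S^{n+1}$, of order two or four in $\pi_{n+1}(X)$, such that $K_{\Delta_n}$ has no fibrewise Einstein metric.
\end{thmx}

The bundle $\Delta_0$ is the mapping torus of the diffeomorphism found in \cite{KPT}. We obtain the others from it by homotopy theory. The space $X$ is an algebra over the little $4$-discs operad, so every based map $\gamma\colon A\to X$ from a connected complex extends to a map $\hat\gamma\colon\Omega^4\Sigma^4A\to X$. The next result computes an obstruction to Einstein metrics on all bundles over spheres that arise in this way. Let $\BSO$ be the infinite loop space that classifies oriented virtual vector bundles of rank one under the tensor product, and put $Z=\Map(\RP^2,\BSO)$.

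\begin{thmx}\label{thm:C}
To each disc bundle $\Delta$ over a finite complex $B$ one can assign a class $\dd(\Delta)\in[B,Z]$, natural under pull-back, with the following properties.
\begin{itemize}
\item[(i)] If $K_\Delta$ has a fibrewise Einstein metric, then $\dd(\Delta)=1$.
\item[(ii)] Let $\gamma\colon A\to X$ be a based map from a finite connected complex, and let $u=\dd(\gamma)\colon A\to Z$. For $m\geq1$ and $x\in\pi_m(\Omega^4\Sigma^4A)$ with stabilisation $x^s\in\pi_m^s(A)$, we have
\[
\dd(\hat\gamma\circ x)=u_*(x^s)\in\pi_m(Z),
\]
where $u_*$ is induced by the infinite loop extension of $u$.
\end{itemize}
\end{thmx}

Before discussing the proof, we record two consequences of Theorem \ref{thm:B}.

\begin{corx}
The map \eqref{eq:comparison} fails to be surjective on $\pi_m$ for every base point and every $m\geq2$ with $m\equiv1,2 \bmod 8$. The group $\pi_1(\Diff(K))$ contains an element of order two that does not come from $\pi_2(\Teich)$.
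\end{corx}

\begin{proof}
Every pull-back of the universal family has a fibrewise Einstein metric. The bundle $\Delta_1$ constructed in Subsection \ref{sub:periodic} has order two.
\end{proof}

\begin{corx}
The bundles $K_{\Delta_n}$ are trivial as topological bundles. They admit no fibrewise metric of non-negative scalar curvature.
\end{corx}

\begin{proof}
The first claim is the Alexander trick. Since $\hat A(K)\neq0$, a metric of non-negative scalar curvature on $K$ has a parallel spinor and is therefore Ricci-flat.
\end{proof}

\begin{rem}
All our classes have finite order. We do not know whether the components of $\Ein$ are rationally contractible.
\end{rem}

The closest earlier result is \cite[Theorem 1.4]{KPT}. It states that the space of positive scalar curvature metrics on $S^4$ has a non-trivial fundamental group and infinitely many non-trivial higher homotopy groups, in unspecified degrees. The argument there uses connected sums of metrics, which are not available for Einstein metrics. The idea of propagating a single exotic diffeomorphism through the loop space structure and Adams periodicity is due to Crowley, Schick and Steimle \cite{CS,CSS}, who work in dimension at least six and detect their classes with the Dirac index. On the circle, our class $\dd$ is a $K$-theoretic counterpart of the invariant of Lin and Mukherjee \cite{LinMukherjee} that is used in \cite{KPT}.

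The little discs operad produces fibrewise connected sums whose summands are permuted by the monodromy. We therefore need the following version of Bauer's connected sum formula \cite{Bauer}; see \cite{Tomlin} for families glued along sections. Here $\BF$ denotes the $\mathrm{Pin}(2)$-equivariant Bauer--Furuta invariant, in the form recalled in Section \ref{sec:prelim}.

\begin{thmx}\label{thm:F}
Let $M'\to B$ be a family of closed, possibly disconnected, spin four-manifolds, and let $\tilde B\to B$ be a finite covering. Let $M\to B$ be obtained from $M'$ by fibrewise spin surgery on an embedding $\tilde B\times S^0\times D^4\to M'$ over $B$. If the fibres of $M$ and $M'$ have vanishing first Betti number, then $\BF(M)$ and $\BF(M')$ are equivalent.
\end{thmx}

\medskip
\noindent\textbf{Outline of the article:}
Section \ref{sec:prelim} collects what we need about monopole maps and real $K$-theory, and solves the Seiberg--Witten equations for an Einstein metric on $K$. In Section \ref{sec:gluing}, we prove Theorem \ref{thm:F} by Bauer's method. Later sections use only its statement. In Section \ref{sec:discs}, we define $\dd$, prove Theorem \ref{thm:C}(ii) and construct the bundles $\Delta_n$. Section \ref{sec:einstein} contains the proofs of Theorem \ref{thm:C}(i), Theorem \ref{thm:B} and Theorem \ref{thm:A}.

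\section{Preliminaries on Monopole Maps}\label{sec:prelim}

All base spaces are finite complexes. Homotopy invariant constructions will also be applied to spaces that are homotopy equivalent to finite complexes. Let $G=\mathrm{Pin}(2)=S^1\cup jS^1\subset\mathrm{Sp}(1)$, and let $s\colon G\to\{\pm1\}$ be the character with kernel $S^1$. The letters $V,V'$ stand for quaternionic vector bundles, on which $G$ acts by scalars. The letters $W,H$ stand for real vector bundles, on which $G$ acts through $s$.

\begin{definition}
A \emph{monopole map} over $B$ is a fibre-preserving $G$-map
\[
f\colon V\oplus W\supseteq\mathcal U\longrightarrow V'\oplus W\oplus H,
\]
defined on an invariant open neighbourhood $\mathcal U$ of the zero section, which has compact zero set and satisfies $f(0,w)=(0,w,0)$. \emph{Equivalence} of monopole maps with the same $H$ is generated by isomorphisms of $V$, $V'$ and $W$, by shrinking $\mathcal U$ around the zero set, by homotopy (that is, by monopole maps over $B\times[0,1]$), and by \emph{suspension}. The last operation is the product with the identity of a bundle of either type.
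\end{definition}

Let $M\to B$ be a family of closed spin four-manifolds with $b_1=0$ and a fibrewise metric. Write $\Lambda^+$ for the bundle of imaginary self-dual two-forms, $H$ for the bundle of its harmonic sections, and $D$ for the Dirac operator. The operator $d^+$ maps the coclosed imaginary one-forms isomorphically onto $H^\perp$, with inverse $P=d^*(d^+d^*)^{-1}$. We normalise the quadratic map $\sigma\colon S^+\to\Lambda^+$ so that the Weitzenb\"ock formula for $D_a=D+a\cdot{}$ reads
\begin{equation}\label{eq:weitz}
\langle D_a^*D_a\phi,\phi\rangle=\langle\nabla_a^*\nabla_a\phi,\phi\rangle+\tfrac14\scal\,|\phi|^2+2\langle d^+a,\sigma(\phi)\rangle .
\end{equation}
Then $|\sigma(\phi)|$ is a positive constant times $|\phi|^2$. The Seiberg--Witten map is
\begin{gather*}
\mu\colon L^2_5(S^+)\oplus\bigl(H^\perp\cap L^2_4(\Lambda^+)\bigr)\longrightarrow L^2_4(S^-\oplus\Lambda^+),\\
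\mu(\phi,\alpha)=\bigl(D\phi+P\alpha\cdot\phi,\ \alpha-\sigma(\phi)\bigr).
\end{gather*}
It is $G$-equivariant and has bounded zero set. It splits as $l+c$, with $l$ linear Fredholm and $c$ quadratic and compact.

We recall the finite-dimensional approximation of Bauer and Furuta \cite{BF}, extended to families in \cite{Szymik,BK}. Fix a bundle of balls that contains the zeros of $\mu$ in its interior. Choose sufficiently large subbundles $V'\subset L^2_4(S^-)$ and $W\subset H^\perp$ of finite rank, put $V=D^{-1}(V')$, and let $p$ be the orthogonal projection to $V'\oplus W\oplus H$. Then $l+pc$ restricts to a monopole map on the open balls in $V\oplus W$. Its equivalence class $\BF(M)$ is independent of all choices and natural in $B$. The bundles $H$ for different metrics are identified by using that the maximal positive subspaces of $H^2$ form a contractible space.

The same procedure applies to any equivariant map of the form $l+c$ that has no zeros on the boundary of the balls and is the inclusion on $H^\perp$. Homotopies of such maps give equivalent results. If the fibres are disconnected, $\mu$ is the product of the maps for the components, with the diagonal action of $G$.

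\begin{example}\label{ex:psc}
Suppose that the fibres have positive scalar curvature and that $H=0$. By \eqref{eq:weitz}, the origin is the only zero of $\mu$, and $l$ is invertible. The homotopy $l+tc=t^{-1}\mu(t\,\cdot)$ shows that $\BF(M)$ is represented by a linear isomorphism.
\end{example}

\begin{example}\label{ex:einstein}
Let $g$ be an Einstein metric on $K$, and let $0\neq h\in H$. Since $g$ is hyperk\"ahler, the scalar curvature vanishes and the bundles $S^+$ and $\Lambda^+$ are trivialised by parallel sections. On parallel sections, $\sigma$ is the Hopf map $\C^2\to\R^3$ up to scale. Put $a=P\alpha$. Since $\alpha\perp h$, formula \eqref{eq:weitz} gives the identity of $L^2$-norms
\begin{equation}\label{eq:energy}
\|\mu(\phi,\alpha)-h\|^2=\|\nabla_a\phi\|^2+\|\alpha\|^2+\|\sigma(\phi)+h\|^2 .
\end{equation}
Hence $\mu^{-1}(h)$ consists of the pairs $(\phi,0)$ with $\phi$ parallel and $\sigma(\phi)=-h$. This is a single $S^1$-orbit.

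Expand \eqref{eq:energy} to second order at such a pair. An element $(\psi,\beta)$ of the kernel of $d\mu$ then satisfies $\beta=0$, $\nabla\psi=0$ and $d\sigma_\phi(\psi)=0$, so it is tangent to the orbit. The index of $d\mu$ is $4-3=1$. Thus $h$ is a regular value of $\mu$.
\end{example}

For classes in the real $K$-theory of a connected space, we write $x\doteq y$ if $x=\pm\ell y$ for a real line bundle $\ell$. Let $\theta\colon S^\xi\to S^{\xi'}$ be a fibre homotopy equivalence between the fibrewise one-point compactifications of two vector bundles. Up to stabilisation, such data are classified by the space $F/O$. After stabilising, both bundles are spin of rank divisible by eight, and their Thom classes satisfy
\[
\theta^*\mathsf t_{\xi'}=\deg(\theta)\,\mathsf t_\xi
\]
for a class $\deg(\theta)\in KO$ of rank $\pm1$. A change of orientations or spin structures changes it only up to $\doteq$. Exactly one representative has rank one and $w_1=0$, and this defines Sullivan's map $e\colon F/O\to\BSO$.

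\begin{theorem}[\cite{BV,MST,AP}]\label{thm:infiniteloop}\leavevmode
\begin{itemize}
\item[(a)] Whitney sum makes $F/O$ an infinite loop space. Its transfer along a finite covering is the fibrewise smash product over the sheets.
\item[(b)] The map $e\colon F/O\to\BSO$ is an infinite loop map.
\item[(c)] After localisation at $2$, the connective spectrum $bso_\otimes$ of $\BSO$ is equivalent to the simply connected cover of the spectrum $KO$.
\end{itemize}
\end{theorem}

\section{Connected Sums along Finite Coverings}\label{sec:gluing}

We now prove Theorem \ref{thm:F}. Following \cite{Bauer}, we switch off the non-linear terms on long necks and then exchange the necks by a slow rotation.

Let $\Omega\subset M'$ be the complement of the interiors of the embedded discs. Choose a fibrewise metric on $\Omega$ that is a round cylinder near each boundary sphere, in the coordinates given by the embedding. Attach to each boundary sphere a neck $S^3\times[-L,L]$, followed by a fixed rotationally symmetric cap of positive scalar curvature. The resulting Riemannian family $N'$ is isomorphic to $M'$.

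The necks come in pairs indexed by $\tilde B$. We parametrise the first neck of a pair from $\Omega$ towards its cap, and the second from its cap towards $\Omega$. The surgery data identify the two necks as Riemannian spin manifolds. Cutting both in the middle and regluing them crosswise gives a family $N''$. It is the disjoint union of $M$ and a family of four-spheres of positive scalar curvature, so $\BF(N'')$ is equivalent to $\BF(M)$ by Example \ref{ex:psc}.

Let $N$ denote either $N'$ or $N''$. Outside $\Omega$, its fibres are conformally flat and satisfy $\scal\geq s_0$ for a constant $s_0>0$. We call a constant \emph{uniform} if it depends neither on the point of $B$ nor on $L$, for large $L$. The fibres have bounded geometry, so the Sobolev embeddings and the elliptic estimates with lower order terms hold with uniform constants.

\begin{lemma}\label{lem:gap}
The non-zero eigenvalues of $d^+d^*$ on $N$ have a uniform positive lower bound. Hence $P\colon L^2_k\to L^2_{k+1}$ is uniformly bounded for every $k$.
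\end{lemma}

\begin{proof}
Outside $\Omega$, we have $2d^+d^*=\nabla^*\nabla+\scal/3$. Let $\beta$ be a unit eigenform of $2d^+d^*$ with eigenvalue $\lambda<s_0/6$. For every function $\zeta$ that vanishes on $\Omega$,
\[
\int|\nabla(\zeta\beta)|^2+(\tfrac13\scal-\lambda)\,\zeta^2|\beta|^2=\int|d\zeta|^2|\beta|^2 .
\]
Thus the integral of $|\beta|^2$ outside the $r$-neighbourhood of $\Omega$ is $O(r^{-2})$, uniformly.

If the lemma fails, there is a sequence of fibres with $L\to\infty$, over a convergent sequence in $B$, each with $b^++1$ orthonormal eigenforms whose eigenvalues tend to zero. Here $b^+$ is the same for $N'$ and $N''$. By the estimate above and elliptic regularity, a subsequence converges to $b^++1$ orthonormal closed self-dual forms on a fibre of $\Omega$ with infinite cylinders attached. This manifold is conformal to a fibre of $M'$ with finitely many points removed. The $L^2$-norm of two-forms is conformally invariant, so the limits extend to $b^++1$ independent harmonic self-dual forms on that fibre. This is impossible.
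\end{proof}

For $R\geq1$, call a fibrewise smooth function $\rho\colon N\to[0,1]$ \emph{$R$-slow} if $\rho=1$ on $\Omega$ and $|\nabla^k\rho|\leq1/R$ for $1\leq k\leq5$. Put
\[
\mu_\rho(\phi,\alpha)=\bigl(D\phi+\rho P\alpha\cdot\phi,\ \alpha-\rho\,\sigma(\phi)\bigr).
\]
In the rest of this section, unlabelled norms are those of the domain and the target of $\mu$.

\begin{lemma}\label{lem:apriori}
There is a uniform constant $C$ with the following property. For every $r>0$, there are uniform constants $\delta>0$ and $R$ such that, for all $R$-slow $\rho$,
\[
\|x\|\leq r\quad\text{and}\quad\|\mu_\rho(x)\|\leq\delta\qquad\Longrightarrow\qquad\|x\|\leq C.
\]
\end{lemma}

\begin{proof}
Write $x=(\phi,\alpha)$, $a=P\alpha$ and $\mu_\rho(x)=(\psi,\beta)$. Then
\[
D_{\rho a}\phi=\psi,\qquad d^+(\rho a)=\rho^2\sigma(\phi)+\rho\beta+(d\rho\wedge a)^+ .
\]
By Lemma \ref{lem:gap}, $\|a\|_{C^0}=O(r)$. We can therefore choose $\delta\leq1$ and $1/R$ so small, depending on $r$, that two conditions hold. First, $\psi'=D_{\rho a}^*\psi$ has norm at most one in $C^0$ and in $L^2$. Second, $2|\langle\rho\beta+(d\rho\wedge a)^+,\sigma(\phi)\rangle|\leq s_0|\phi|^2/8$ at every point. Then \eqref{eq:weitz} gives
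\[
\tfrac12d^*d|\phi|^2+\bigl(\tfrac14\scal-\tfrac18s_0\bigr)|\phi|^2+2\rho^2|\sigma(\phi)|^2\leq|\psi'||\phi| .
\]
On $\Omega$ we have $\rho=1$, so the quartic term controls the quadratic one up to a constant. Outside $\Omega$ we have $\scal\geq s_0$. Hence
\[
\tfrac12d^*d|\phi|^2+\tfrac18s_0|\phi|^2\leq|\psi'||\phi|+C_1\mathbf 1_\Omega
\]
with $C_1$ uniform and independent of $r$. The maximum principle bounds $\phi$ in $C^0$, and integration bounds it in $L^2$.

It follows that $\alpha=\beta+\rho\sigma(\phi)$ is bounded in $C^0\cap L^2$. So $a$ is bounded in $L^2_1$ by Lemma \ref{lem:gap}, and in $C^0$ by the interior $L^p$-estimates for $d^*+d^+$. The equation $D\phi=\psi-\rho a\cdot\phi$ bounds $\phi$ in $L^2_1$. Since $C^0\cap L^2_k$ is an algebra, the two equations improve bounds for $(\phi,a)$ in $L^2_k$ to bounds in $L^2_{k+1}$ for $k\leq4$. None of these bounds depends on $r$.
\end{proof}

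\begin{proof}[Proof of Theorem \ref{thm:F}]
The constant function $1$ is $R$-slow for every $R$, so all zeros of $\mu$ have norm at most $C$. Take $\delta$ and $R$ from Lemma \ref{lem:apriori} for $r=4C$. Let $\rho$ be an $R$-slow function of the distance to $\Omega$ that vanishes beyond some distance independent of $L$. The functions $1-t(1-\rho)$ are $R$-slow for $t\in[0,1]$. Hence the maps $\mu'_\rho$ on $N'$ and $\mu''_\rho$ on $N''$ represent $\BF(N')$ and $\BF(N'')$, on any balls whose boundaries lie in the region $C<\|x\|\leq4C$.

We next define an isomorphism $\Phi$ from spinors and forms on $N'$ to those on $N''$. Let $\vartheta\colon[-L,L]\to[0,\pi/2]$ be zero on $[-L,-L/2]$ and $\pi/2$ on $[L/2,L]$, with derivatives of size $O(1/L)$. On a pair of necks, a section is a pair $(x_1,x_2)$, and we put
\[
\Phi(x_1,x_2)=(\cos\vartheta\,x_1+\sin\vartheta\,x_2,\ -\sin\vartheta\,x_1+\cos\vartheta\,x_2).
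\]
This extends by $-1$ over the cap of the first neck and by the identity elsewhere. The formula is the same for every pair, so $\Phi$ is globally defined, whatever the monodromy of $\tilde B$. It commutes with $G$, preserves $L^2$-norms, and is the identity on the support of $\rho$ for large $L$. It preserves Sobolev norms and intertwines $D$, $d^*$ and $d^+d^*$ up to errors of size $O(1/L)$.

By Lemma \ref{lem:gap} and the resolvent identity, $\Phi$ also intertwines the harmonic projections $\Pi',\Pi''$, and the operators $P$, up to $O(1/L)$. Let $\Phi_1$ be equal to $\Phi$ on spinors and to
\[
\Pi''\Phi\,\Pi'+(1-\Pi'')\Phi(1-\Pi')
\]
on $\Lambda^+$. Then $\Phi_1=\Phi+O(1/L)$ is an isomorphism that respects the splittings $H\oplus H^\perp$. On the ball of radius $2C$, we obtain
\[
\Phi_1^{-1}\circ\mu''_\rho\circ\Phi_1-\mu'_\rho=O(1/L).
\]
On the boundary of this ball, $\|\mu'_\rho\|>\delta$. So for large $L$, the straight-line homotopy between the two maps has no zeros there. Along the homotopy, the linear part on spinors is a zeroth order perturbation of $D$, the non-linear part is compact, and the restriction to $H^\perp$ is the inclusion. The finite-dimensional approximations are therefore equivalent.

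Finally, $\Phi_1$ changes a unit harmonic form by $O(1/L)$ on $\Omega$, and $\Omega$ carries all of $H^2$. Hence the identification of the two bundles $H$ is homotopic to the cohomological one.
\end{proof}

\section{Real $K$-Theory of Disc Bundles}\label{sec:discs}

\subsection{The invariant and the little discs operad}

Let $\Delta\to B$ be a disc bundle, and let $S_\Delta=\Delta\cup(B\times D^4)$ be the associated $S^4$-bundle. Since $(D^4,S^3)$ is $3$-connected, the constant spin structure outside $\Delta$ extends uniquely to a fibrewise spin structure on $S_\Delta$. The same holds for $K_\Delta$.

For $S_\Delta$ we have $H=0$. The Pontryagin--Thom collapse turns $\BF(S_\Delta)$ into a fibrewise $G$-map $b\colon S^{V\oplus W}\to S^{V'\oplus W}$. It is a homotopy equivalence on each fibre, by Example \ref{ex:psc} applied to a round metric. The group $G$ acts freely on $S^3=\mathrm{Sp}(1)$ with quotient $\RP^2$. Pulling $b$ back to $B\times S^3$ and dividing by $G$, we get a fibre homotopy equivalence over $B\times\RP^2$, and hence a class
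\[
\lambda(\Delta)\in[B\times\RP^2,F/O].
\]

\begin{definition}
We put $\dd(\Delta)=e\circ\lambda(\Delta)\in[B\times\RP^2,\BSO]=[B,Z]$.
\end{definition}

This class is natural in $B$ and is $1$ for trivial bundles.

As a model for $X$, take the space of submanifolds of $D^4\times\R^\infty$ that agree with $D^4\times\{0\}$ near $S^3\times\R^\infty$ and are diffeomorphic to it relative to the boundary. The little $4$-discs operad $\mathcal C$ acts on $X$ by inserting rescaled copies, and the standard disc is the unit. A based map $\gamma\colon A\to X$ therefore extends to a map $\hat\gamma$ on the free algebra
\[
CA=\Bigl(\coprod_{q\geq0}\mathcal C(q)\times_{\Sigma_q}A^q\Bigr)\Big/\!\sim,
\]
in which discs labelled by the base point are deleted. For connected $A$, the natural map $CA\to\Omega^4\Sigma^4A$ is a weak equivalence \cite{May}.

\begin{proof}[Proof of Theorem \ref{thm:C}(ii)]
Let $\hat u\colon CA\to\Omega^\infty\Sigma^\infty A\to Z$ be the restriction of the infinite loop extension of $u$. Let $F_q\subset CA$ be the subspace of configurations with at most $q$ discs. It suffices to show that $\dd(\hat\gamma)=\hat u$ on every $F_q$.

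We first compare the two classes on $B_q=\mathcal C(q)\times_{\Sigma_q}A^q$. Let $p\colon\tilde B_q\to B_q$ be the $q$-fold covering given by marking one disc, and let $\mathrm{ev}\colon\tilde B_q\to A$ record its label. By the definition of the transfer, $\hat u$ pulls back to $p_!(\mathrm{ev}^*u)$ on $B_q$.

Over a point of $B_q$ with labels $a_1,\dots,a_q$, the sphere associated with $\hat\gamma$ is obtained by surgery from the disjoint union of $S^4$ and the spheres $S_{\gamma(a_1)},\dots,S_{\gamma(a_q)}$. Little discs are embedded by translations and dilations, so these surgeries are compatible with the fibrewise spin structures. By Theorem \ref{thm:F} and Example \ref{ex:psc}, the monopole map of this family is the product over the sheets of $p$ of $\mathrm{ev}^*\BF(S_\gamma)$. By Theorem \ref{thm:infiniteloop}(a), $\lambda(\hat\gamma)$ pulls back to $p_!(\mathrm{ev}^*\lambda(\gamma))$. By Theorem \ref{thm:infiniteloop}(b), $\dd(\hat\gamma)$ pulls back to $p_!(\mathrm{ev}^*u)$.

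Now argue by induction on $q$, in the cohomology theory represented by $Z$. If the difference of $\dd(\hat\gamma)$ and $\hat u$ vanishes on $F_{q-1}$, then on $F_q$ it comes from a class on
\[
F_q/F_{q-1}=\mathcal C(q)_+\wedge_{\Sigma_q}A^{\wedge q}.
\]
We have just seen that this class vanishes on $B_q$. The map $A_+\to A$ has a stable section, and the extended power of that section is a stable section of $(B_q)_+\to F_q/F_{q-1}$. So the class is zero.
\end{proof}

\subsection{An exotic involution}

Let $\tau$ be an involution of $S^4$ whose fixed set is a two-sphere. Either of its two spin lifts $\tilde\tau$ satisfies $\tilde\tau^2=-1$. For an invariant metric, the map $b\colon S^{V\oplus W}\to S^{V'\oplus W}$ can be chosen equivariant for the group
\[
\Gamma=(G\times\langle\tilde\tau\rangle)/\langle(-1,\tilde\tau^2)\rangle .
\]
The element $I=j\tilde\tau\in\Gamma$ has order two. Miyazawa's invariant \cite{Miyazawa} of $\tau$ is $|\deg b^I|$, where $b^I$ is the restriction of $b$ to the fixed sets of $I$. We use the following result, in which $\tau$ is the deck transformation of a double cover branched along a Cappell--Shaneson knot.

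\begin{theorem}[Kang--Park--Taniguchi {\cite[Sections 1, 4 and 5]{KPT}}]\label{thm:KPT}
The standard four-sphere has a smooth involution $\tau$ whose fixed set is a two-sphere and for which $|\deg b^I|=3$.
\end{theorem}

Since $\Diff^+(S^4)\simeq SO(5)\times\Diff_\partial(D^4)$, extension by the identity is an isomorphism $\pi_0\Diff_\partial(D^4)\cong\pi_0\Diff^+(S^4)$. So there is a disc bundle $\Delta_0\to S^1$, of order at most two in $\pi_1(X)$, such that $S_{\Delta_0}$ is the mapping torus of $\tau$. The next computation is a $K$-theoretic analogue of \cite[Theorem 1.6]{KPT}.

\begin{prop}\label{prop:w2}
The class $\dd(\Delta_0)\in KO(S^1\times\RP^2)$ has non-zero second Stiefel--Whitney class on $S^1\times\RP^1$.
\end{prop}

\begin{proof}
Let $\tilde\tau$ be the lift that defines the spin structure of $S_{\Delta_0}$. The spaces $V$ and $V'$ are modules of the same dimension over the simple algebra $\mathbb H\otimes_\R\C$, where the imaginary unit of $\C$ acts by $\tilde\tau$. They are therefore isomorphic as representations of $\Gamma$. After a suspension, $b$ is a self-map of the sphere of a spin representation of dimension divisible by eight. Its $KO$-degree is an element of $RO(\Gamma)$ with character $g\mapsto\deg b^g$, see \cite[Section 9.7]{tomDieck}.

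If $g$ has no non-zero fixed vector in $V$, then $b^g$ is homotopic to the identity. This applies to all elements of $jS^1$, which square to $-1$. It also applies to all but finitely many elements of $S^1$ and of $\tilde\tau S^1$. By continuity, the character is $1$ on these three components of $\Gamma$. All elements of the fourth component are conjugate to $I$.

Extend $s$ to $\Gamma$ by $s(\tilde\tau)=1$, and let $\chi\colon\Gamma\to\{\pm1\}$ be the character with kernel $G$. The product $(1-\chi)(1-s)$ has character $4$ on $IS^1$ and $0$ elsewhere. Hence the degree is
\[
1+m(1-\chi)(1-s),\qquad m=\tfrac14(\deg b^I-1).
\]
The multiplicity $m$ is an integer, so Theorem \ref{thm:KPT} gives $m=-1$.

The fibre homotopy equivalence $\lambda(\Delta_0)$ over $S^1\times\RP^2=(\R\times S^3)/(\Z\times G)$ is associated with $b$ through the homomorphism $\Z\times G\to\Gamma$ that sends $1\in\Z$ to $\tilde\tau$. The characters $\chi$ and $s$ become the non-trivial line bundles on $S^1$ and $\RP^2$. The class $1-(1-\chi)(1-s)$ has rank one and $w_1=0$, so it equals $\dd(\Delta_0)$. Its second Stiefel--Whitney class is $w_1(\chi)w_1(s)$.
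\end{proof}

\subsection{Periodic families of disc bundles}\label{sub:periodic}

Let $A=S^1\cup_2e^2$. Since $\Delta_0$ has order two, its classifying map extends to a map $\gamma\colon A\to X$. Let $i$ denote the inclusion of the bottom cell of a Moore space, $\eta$ the Hopf map, and $\mathsf b\in\pi_8(KO)$ the Bott class. We need to know that Adams periodicity is already present on $\Sigma^4A=S^5\cup_2e^6$.

\begin{lemma}\label{lem:periodic}
For every $k\geq0$, there is a class $x_k\in\pi_{8k+5}(\Sigma^4A)$ with $4x_k=0$ whose Hurewicz image in $\widetilde{KO}_{8k+5}(\Sigma^4A)$ is $\mathsf b^k[i]$.
\end{lemma}

\begin{proof}
The group $\widetilde{KO}_{8k+5}(\Sigma^4A)\cong\Z/2$ is generated by $\mathsf b^k[i]$, and complexification maps it isomorphically to $\widetilde K_1(\Sigma^4A)$. So it suffices to find classes that are non-zero in complex $K$-homology. We take $x_0=i$.

By \cite[Section 12]{Adams}, the mod $2$ and mod $4$ Moore spectra have self-maps of degree eight that induce isomorphisms in $K$-theory. For the mod $2$ self-map $v$, the composite of $v\circ i$ with the projection to the top cell is the element of order two in $\pi_7^s$.

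By \cite{Toda}, the element $\sigma'''$ of order two in $\pi_{12}(S^5)\cong\Z/30$ stabilises to that element, and $\pi_{13}(S^5)\cong\Z/2$. The composite $(2\iota_5)\circ\sigma'''$ has order at most two and is stably trivial, so it is zero. Hence $\sigma'''$ has a coextension $x_1\colon S^{13}\to\Sigma^4A$. Stably, $x_1$ and $v\circ i$ differ by an element of $i\circ\pi^s_8$. As $\pi^s_8$ is finite, this element is zero in $K$-homology. Thus $x_1$ is non-zero in $K$-homology. Moreover, $2x_1\in i_*\pi_{13}(S^5)$ by \cite[Proposition 1.8]{Toda}, so $4x_1=0$.

Extend $x_1$ to a map $\bar x_1$ on $Q=S^{13}\cup_4e^{14}$. The space $Q$ is $12$-connected and $\Sigma^8Q$ has dimension $22$. By Freudenthal's theorem, the mod $4$ self-map is realised by a map $v'\colon\Sigma^8Q\to Q$. For $k\geq2$, put
\[
x_k=\bar x_1\circ v'\circ\Sigma^8v'\circ\dots\circ\Sigma^{8(k-2)}v'\circ i .
\]
The class $i$ has order four and generates $\widetilde K_1(\Sigma^{8(k-1)}Q)$. The suspensions of $v'$ are isomorphisms on $\widetilde K_1$, and $\bar x_1$ is surjective on $\widetilde K_1$. So $x_k$ has the required properties.
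\end{proof}

We regard $x_k$ as an element of $\pi_{8k+1}(\Omega^4\Sigma^4A)$ and define
\[
\Delta_{8k}=\hat\gamma\circ x_k\in\pi_{8k+1}(X),\qquad
\Delta_{8k+1}=\hat\gamma\circ(x_k\eta)\in\pi_{8k+2}(X),
\]
where $x_k\eta$ is formed in $\pi_{8k+6}(\Sigma^4A)$. These classes are annihilated by $4$ and $2$, respectively.

\begin{prop}\label{prop:nonzero}
We have $\dd(\Delta_n)\neq1$ for all $n\geq0$ with $n\equiv0,1\bmod8$.
\end{prop}

\begin{proof}
Theorem \ref{thm:infiniteloop}(c) provides a map of spectra $bso_\otimes\to KO_{(2)}$ that is an isomorphism on $\pi_2$. Composing it with the stable extension of $u=\dd(\gamma)$ gives a map
\[
\bar u\colon\Sigma^\infty A\longrightarrow\Map(\RP^2_+,KO_{(2)}).
\]
The target is a $KO$-module, so $\bar u_*$ factors through the $KO$-Hurewicz homomorphism. With $y=\bar u_*[i]\in KO^{-1}(\RP^2)$, Lemma \ref{lem:periodic} gives
\[
\bar u_*(x_k)=\mathsf b^ky,\qquad\bar u_*(x_k\eta)=\mathsf b^k\eta y .
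\]
By Theorem \ref{thm:C}(ii), it remains to show that $y\neq0$ and $\eta y\neq0$.

As $\pi_1(bso_\otimes)=0$, the class $y$ lies in $\widetilde{KO}(\Sigma\RP^2)$. Since $\widetilde{KO}(S^3)=0$, this group injects into $\widetilde{KO}(\Sigma\RP^1)\cong\Z/2$. The image of $y$ is non-zero by Proposition \ref{prop:w2}. Hence $y=\eta(s-1)$, where $s$ is the non-trivial line bundle on $\RP^2$.

The class $\eta y=\eta^2(s-1)$ pulls back to $(\xi-2)(s-1)$ on $S^2\times\RP^2$, where $\xi$ is the Hopf bundle viewed as a real plane bundle. Put $z=w_2(\xi)$ and $t=w_1(s)$. The total Stiefel--Whitney class of this product is
\[
\frac{1+z+t^2}{(1+z)(1+t^2)}=1+zt^2\neq1 .\qedhere
\]
\end{proof}

\section{Applications to Einstein Metrics}\label{sec:einstein}

To relate $\dd(\Delta)$ to the geometry of $K_\Delta$, we count solutions of the perturbed Seiberg--Witten equations in real $K$-theory. This is a variant of the $K$-theoretic invariants of Baraglia and Konno \cite{BK}. As in \cite{BaragliaMod2}, we keep the symmetry $j$ by letting the perturbation run over the whole sphere of $H$.

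Let $f$ be a monopole map over $B$ with $H=B\times\R^3$ and $\operatorname{rk}_{\mathbb H}V=\operatorname{rk}_{\mathbb H}V'+1$. The map $\BF(K_\Delta)$ is of this type. The group $G$ acts antipodally, through $s$, on the unit sphere $S^2\subset\R^3$, and it acts freely on $V\setminus0$. We obtain a fibre bundle
\[
\pi\colon Y=\bigl(S^2\times((V\setminus0)\times_BW)\bigr)/G\longrightarrow B\times\RP^2 .
\]
Its fibres are products of a complex projective space and a vector space. We use a bar for the vector bundles on $Y$ associated with $G$-bundles on $B$, and we again write $s$ for the line bundle of the character $s$.

Let $T$ be the vertical tangent bundle of $\pi$, and let $E=\bar V'\oplus\bar W\oplus3s$. The adjoint representation of $G$ is $s$, so $T\oplus s\cong\bar V\oplus\bar W$. Therefore
\[
T-E=\bar V-\bar V'-4s .
\]
This virtual bundle has rank zero. It is spin, because $4s$ is spin and the structure groups of $\bar V$ and $\bar V'$ lift to simply connected groups of the form $\mathrm{Sp}(q)\times\mathrm{Sp}(1)$. After a suspension of $f$, we may thus assume that $T$ and $E$ are spin of the same rank, divisible by eight.

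Choose a relatively compact invariant open neighbourhood $\mathcal U_0$ of the zero set of $f$, and choose $\varepsilon>0$ smaller than the minimum of $|f|$ on $\partial\mathcal U_0$. The formula
\[
F(h,v,w)=f(v,w)-\varepsilon h
\]
defines a section of $E$ over the part of $Y$ given by $\mathcal U_0$. The right-hand side never vanishes for $v=0$, so the zero set of $F$ is compact. Pulling back the Thom class gives a compactly supported class $F^*\mathsf t_E$ on $Y$, and we set
\[
\omega(f)=\pi_!(F^*\mathsf t_E)\in KO(B\times\RP^2).
\]
The fibres of $\pi$ are simply connected. Hence a change of orientations or spin structures changes $\omega(f)$ only up to $\doteq$. Homotopy invariance and excision show that it is independent of $\mathcal U_0$ and $\varepsilon$. Together with the Thom isomorphism for suspensions, they show that, up to $\doteq$, it depends only on the equivalence class of $f$. We write $\omega(K_\Delta)$ for $\omega(\BF(K_\Delta))$.

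\begin{lemma}\label{lem:vanishing}
If $K_\Delta$ has a fibrewise Einstein metric, then $f$ and $\varepsilon$ can be chosen so that $F$ is fibrewise transverse to zero and its zero set is the image of a section $z$ of $\pi$. For every $x\in KO(Y)$, we then have
\begin{equation}\label{eq:evaluate}
\pi_!(x\cdot F^*\mathsf t_E)\doteq z^*x .
\end{equation}
In particular, $\omega(K_\Delta)\doteq1$.
\end{lemma}

\begin{proof}
Use the Einstein metric to define $\mu=l+c$, and fix balls that contain its zeros. The map $\mu$ is proper on closed bounded sets, so there is an $\varepsilon>0$ with $\|\mu\|>2\varepsilon$ on their boundaries. By Example \ref{ex:einstein}, for each point of $B\times S^2$ the equation $\mu=\varepsilon h$ has exactly one $S^1$-orbit of solutions, and this orbit is regular.

Since $c$ comes from a compact bilinear map, $l+pc$ converges to $\mu$ in $C^1$ on the balls, uniformly over $B$, as $V'$ and $W$ grow. By properness and the implicit function theorem on a slice for the circle action, the equation $l+pc=\varepsilon h$ also has exactly one orbit of solutions for large $V'$ and $W$. This orbit is regular and close to the original one, and it automatically lies in $V\oplus W$. This proves the first claim.

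It follows that $F^*\mathsf t_E$ is a Thom class of a fibrewise tubular neighbourhood of $z$, for the spin structure that $dF$ transports from $z^*E$ to $z^*T$. This structure differs from the given one by a sign and a real line bundle, which proves \eqref{eq:evaluate}.
\end{proof}

\begin{prop}\label{prop:omega}
For every disc bundle $\Delta$, we have $\omega(K_\Delta)\doteq\dd(\Delta)$.
\end{prop}

\begin{proof}
Fix one Einstein metric on $K$. Let $f$ be the constant monopole map over $B$ that Lemma \ref{lem:vanishing} provides for it, with associated $Y$, $F$ and $z$. Let $b$ be a monopole map from $U=V_1\oplus W_1$ to $U'=V_1'\oplus W_1$ that represents $\BF(S_\Delta)$. After a suspension, $U$ and $U'$ are equivariantly spin of rank divisible by eight. By Theorem \ref{thm:F}, the product $f\times b$ represents $\BF(K_\Delta)$.

All zeros of $f\times b-\varepsilon h$ have non-zero component in $V$. They therefore lie in the total space of the vector bundle $\bar U\to Y$, which is an open subset of the space that defines $\omega(f\times b)$. There the pulled back Thom class is
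\[
F^*\mathsf t_E\cdot\bar b^{\,*}\mathsf t_{\bar U'}=F^*\mathsf t_E\cdot\deg(\bar b)\cdot\mathsf t_{\bar U},
\]
where $\bar b$ is the fibre homotopy equivalence over $Y$ induced by $b$. Integrating first along $\bar U$ and then using \eqref{eq:evaluate}, we find
\[
\omega(K_\Delta)\doteq\pi_!\bigl(\deg(\bar b)\cdot F^*\mathsf t_E\bigr)\doteq\deg(z^*\bar b).
\]
The map $z^*\bar b$ is associated with $b$ through the principal $G$-bundle over $B\times\RP^2$ formed by the solutions of $f=\varepsilon h$, $h\in S^2$. By the proof of Lemma \ref{lem:vanishing}, this bundle is isomorphic to the one formed by the solutions of $\mu=\varepsilon h$. By Example \ref{ex:einstein}, the latter is $B\times S^3$, where $S^3$ is a sphere of parallel spinors. Hence $z^*\bar b$ represents $\lambda(\Delta)$, and its degree is $\dd(\Delta)$ up to $\doteq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(i)]
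If $K_\Delta$ has a fibrewise Einstein metric, then $\dd(\Delta)\doteq1$ by Lemma \ref{lem:vanishing} and Proposition \ref{prop:omega}. Since $\dd(\Delta)$ has rank one and $w_1=0$, it equals $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The bundles $\Delta_n$ of Subsection \ref{sub:periodic} are annihilated by four and satisfy $\dd(\Delta_n)\neq1$ by Proposition \ref{prop:nonzero}. Now apply Theorem \ref{thm:C}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $\varphi\colon S^n\to\Diff_\partial(D^4)\subset\Diff(K)$ be a based clutching function for $\Delta_n$. Its class is annihilated by four. The orbit map $\psi\mapsto\psi^*g$ induces a homomorphism on $\pi_n$, so the class of
\[
S^n\longrightarrow\Ein,\qquad x\longmapsto\varphi(x)^*g,
\]
is also annihilated by four. Suppose that this map extends over $D^{n+1}$. The extension over one hemisphere of $S^{n+1}$ and the constant metric $g$ over the other then glue to a fibrewise Einstein metric on $K_{\Delta_n}$. This contradicts Theorem \ref{thm:B}. So the class has order two or four in $\pi_n(\Ein,g)$, and a multiple of it has order two.
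\end{proof}

\end{document}
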